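\documentclass[twoside]{article}

\usepackage{a4wide, amsmath, amssymb, mathptmx, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{conjecture}[theorem]{\sc Conjecture}
\newtheorem{question}[theorem]{\sc Questions}
\newtheorem{definition}[theorem]{\sc Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\hG}{{\hat \Gamma}}
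\newcommand{\one}{{\mathbf 1}}

\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\title{On Kontsevich's conjecture on local systems fixed by Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Kontsevich conjectured that the action of Frobenius on local systems on a curve over a finite field is modelled by an algebraic endomorphism of the tensor category of complex local systems on a surface of the same genus. We disprove this for every curve of genus at least $2$. The proof rests on a power-saving bound for the number of \'etale $\SL(2,\FF_{p^j})$-coverings of a curve in characteristic $p$.

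For endomorphisms that are regular on the moduli spaces we find a second obstruction, which involves only the numbers of fixed points.
\end{abstract}

\section*{Introduction}

Let $C_0$ be a smooth projective geometrically connected curve of genus $g\ge 1$ over a finite field $\FF_q$ of characteristic $p$ and let $C=C_0\otimes \bar \FF_q$. The Frobenius $\Fr$ permutes the set $\Irr(C)$ of isomorphism classes of irreducible $\ell$-adic local systems on $C$. In \cite{Dr} Drinfeld counted the fixed points of $\Fr^n$ in rank $2$ and found an answer that looks like a Lefschetz fixed point formula. Yu \cite{Yu} extended this to all ranks, proving a conjecture of Deligne.

One would like to see a space and a self-map behind these formulas. Deligne \cite{De} proposed a $p$-adic analytic construction, which was recently carried out by Abe and Yu \cite{AY} (see also \cite{OS}). Kontsevich \cite{Ko} proposed an algebraic one. Let $\Sigma$ be a closed oriented surface of genus $g$, let $\Gamma$ be its fundamental group and let $\Loc(\Sigma)$ be the category of complex local systems on $\Sigma$. He conjectured that this tensor category has an algebraic endomorphism $\Phi$ whose periodic objects match those of $\Fr$, compatibly with tensor operations and with the Galois action (see Conjecture \ref{conj}). This is true for $g=1$. In higher genus, as Kontsevich points out, $\Phi$ cannot come from an endomorphism of $\Gamma$, and the conjecture asks instead for an endomorphism of the much larger pro-algebraic completion. To our knowledge this case has not been decided for any curve. Our main result decides it for all of them:

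\begin{theorem}\label{main}
Assume that $g\ge 2$ and let $\Phi$ be any endomorphism of the tensor category $\Loc(\Sigma)$. Then for all sufficiently divisible $n$ there is no bijection
$$\Irr(\Sigma)^{\Phi^n}\longrightarrow \Irr(C)^{\Fr^n}$$
that preserves ranks and multiplicities in tensor products. In particular, Kontsevich's conjecture fails for every curve of genus at least $2$.
\end{theorem}

The theorem assumes nothing about algebraicity of $\Phi$ or about the Galois action. We show that if $\Phi$ has enough periodic objects in rank one, then it has too many periodic objects with monodromy group $\PSL(2,\FF_{p^j})$. For this we need the following estimate, which holds over an arbitrary algebraically closed field.

\begin{theorem}\label{main2}
Let $C$ be a smooth connected projective curve of genus $g\ge 2$ over an algebraically closed field of characteristic $p$. There exists $\varepsilon>0$ such that, as $Q$ runs over the powers of $p$, the number of isomorphism classes of absolutely irreducible representations $\pi_1(C)\to \SL(2,\FF_Q)$ is $O(Q^{6g-6-\varepsilon})$.
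\end{theorem}

The group $\Gamma$ has at least $(1-o(1))Q^{6g-6}$ such representations. So almost all \'etale $\SL(2,\FF_Q)$-coverings of a lifting of $C$ to characteristic zero fail to come from $C$. It is classical that the specialization map $\hG\to\pi_1(C)$ is not injective, since $p$-ranks drop. From Theorem \ref{main2} we deduce that this map also has no continuous section (see Corollary \ref{no-section}).

In the proof we follow Lange and Stuhler \cite{LS} and view representations as vector bundles that are periodic under the Frobenius pull-back. This operation multiplies the class of the theta divisor by $p^2$, which bounds the number of periodic points by $O(Q^{6g-6})$. The saving comes from stable bundles that Frobenius destabilizes. Their existence on every curve is due to Lange and Pauly \cite{LP}, and their effect on the degree of the pull-back map was computed in genus $2$ in \cite{LP} and \cite{Os}. Related results are the density of periodic bundles \cite{DuM} and the counts of branched $\PSL(2,\FF_p)$-coverings with bad reduction in \cite{BW}.

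\medskip

One could try to save the conjecture by disregarding monodromy groups of order divisible by $p$. If $\Phi$ acts on the moduli spaces by morphisms, rather than by rational maps (see Definition \ref{regular}), then this does not help:

\begin{theorem}\label{main3}
Let $g\ge 2$ and $N\ge 2$, with $(g,N)\ne (2,2)$. Let $\Phi$ be an endomorphism of $\Loc(\Sigma)$ that is regular in ranks $1$ and $N$. Then for some $n$ the number of rank one local systems on $\Sigma$ fixed by $\Phi^n$ differs from the number of rank one local systems on $C$ fixed by $\Fr^n$.
\end{theorem}

Here the reason is that $\Phi$ would have to expand Goldman's symplectic form, while the volumes that can occur on the real locus are bounded.

\medskip

Section 1 states the conjecture and collects the facts about groups and moduli spaces that we use. Theorems \ref{main2} and \ref{main} are proved, in this order, in Section 2. Section 3 contains the proof of Theorem \ref{main3} and ends with two questions.

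\subsection*{Notation}

We identify $\Loc(\Sigma)$ with the category of finite dimensional complex representations of $\Gamma$ and write $\one$ for its unit object. An \emph{endomorphism} of $\Loc(\Sigma)$ is an exact $\CC$-linear symmetric monoidal functor from this category to itself. The set of isomorphism classes of irreducible $V$ with $\Phi^n(V)\simeq V$ is denoted by $\Irr(\Sigma)^{\Phi^n}$. An object is \emph{periodic} if $\Phi^n(V)\simeq V$ for some $n\ge 1$. The \emph{multiplicity} of $W$ in $U\otimes V$ is $\dim \Hom(W,U\otimes V)$.

Local systems on $C$ are lisse $\bar \QQ_\ell$-sheaves for a fixed prime $\ell\ne p$. We write $\pi_1(C)$ for the \'etale fundamental group and $\hG$ for the profinite completion of $\Gamma$. Homomorphisms of profinite groups are continuous. Lifting $C$ to characteristic zero, we fix a surjective specialization map $\spe:\hG\to \pi_1(C)$ (see \cite[Expos\'e X]{SGA1}).

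For a topologically finitely generated profinite group $G$ we let $s_m(G)$ be the number of open normal subgroups $N$ such that $G/N$ is simple of order $m$. This number is finite.

The letter $Q$ always stands for a power of $p$. The degree of a non-dominant rational map is $0$.

\section{Preliminaries}

\subsection{Kontsevich's conjecture}

By Lafforgue's theorem \cite{La} the irreducible local systems on $C$ that are fixed by a power of $\Fr$ are motivic, and the Galois group of $\QQ$ acts on their isomorphism classes. In our notation the conjecture of \cite[Section 1]{Ko} reads as follows.

\begin{conjecture}\emph{(Kontsevich)}\label{conj}
There exists an endomorphism $\Phi$ of $\Loc(\Sigma)$ with the following properties.
\begin{enumerate}
\item For every $N\ge 1$ it acts on the moduli stack of irreducible local systems of rank $N$ by a rational map defined over $\QQ$.
\item For all $n, N\ge 1$ the irreducible rank $N$ local systems on $C$ fixed by $\Fr^n$ can be identified with the irreducible rank $N$ local systems on $\Sigma$ with coefficients in $\bar \QQ$ fixed by $\Phi^n$. These identifications are compatible with the Galois action and with tensor constructions.
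\end{enumerate}
\end{conjecture}

Of the compatibility with tensor constructions we keep only the requirement that multiplicities are preserved. The proof of Theorem \ref{main} uses only local systems with finite monodromy. These are defined over $\bar \QQ$, so the theorem holds with coefficients in either $\bar \QQ$ or $\CC$.

\begin{example}
Let $g=1$ and let $\alpha$ be the Frobenius endomorphism of the Jacobian $J$ of $C_0$. Put $\Lambda=\End_{\FF_q} J$ if $\alpha\notin \ZZ$ and $\Lambda=\ZZ^2$ otherwise. By \cite[Theorem 1]{Le} we have $J(\FF_{q^n})\simeq \Lambda/(\alpha^n-1)\Lambda$ for all $n$. Identify $\Gamma$ with $\Lambda$ and let $\Phi$ be the pull-back by $\alpha$. All irreducible local systems have rank one, and both sets of fixed points are the character group of $J(\FF_{q^n})$. So the conjecture holds. Rank one examples of this kind were Kontsevich's motivation.
\end{example}

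\subsection{Periodic local systems with finite monodromy}

\begin{lemma}\label{idempotent}
For every endomorphism $\Phi$ of $\Loc(\Sigma)$ there is an endomorphism $e$ of $\hG$ with $e^2=e$ such that a local system with finite monodromy is periodic if and only if the corresponding representation of $\hG$ is trivial on $\ker e$.
\end{lemma}

\begin{proof}
The local systems with finite monodromy form the category of representations of $\hG$. On it we have the forgetful fibre functor $\eta$ and the fibre functor $\eta\circ \Phi$. Their tensor isomorphisms form a torsor under the profinite group scheme $\hG$ over $\CC$ (see \cite[Theorem 3.2]{DM}). This torsor is an inverse limit of non-empty finite $\CC$-schemes, so it has a $\CC$-point. Using this point we transport the action of $\Gamma$ on $\eta\circ \Phi$ to an action on $\eta$ by tensor automorphisms, that is, to a homomorphism $\Gamma\to \hG$. Its extension $\psi:\hG\to \hG$ satisfies $\Phi(\rho)\simeq \rho\circ \psi$ for every representation $\rho$ of $\hG$.

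Let $K_m$ be the intersection of the kernels of all homomorphisms from $\hG$ to groups of order at most $m$. These subgroups are open, they form a basis of neighbourhoods of $1$, and $\psi(K_m)\subset K_m$. On the finite group $\hG/K_m$ the sequence $\psi^{i!}$ is eventually constant and its value is idempotent. So $\psi^{i!}$ converges to an idempotent endomorphism $e$, and for a given $\rho$ we have $\rho\circ\psi^{i!}=\rho\circ e$ for large $i$.

If $\rho$ is periodic then $\rho\simeq \rho\circ e$, so $\rho$ is trivial on $\ker e$. Conversely, $x^{-1}e(x)\in \ker e$ for all $x\in \hG$. So if $\rho$ is trivial on $\ker e$ then $\rho=\rho\circ e$, and $\rho$ is periodic.
\end{proof}

Next we explain how ranks and multiplicities detect finite quotients. Let $G$ be a group and consider its finite dimensional irreducible representations over an algebraically closed field of characteristic zero. We call a finite non-empty set $S$ of their isomorphism classes \emph{closed} if for all $U,V\in S$
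$$\sum_{W\in S}\dim \Hom(W,U\otimes V)\cdot \rk W=\rk U\cdot \rk V .$$
Equivalently, $U\otimes V$ is a direct sum of members of $S$. We call $\sum_{V\in S}(\rk V)^2$ the \emph{order} of $S$, and we say that $S$ is \emph{simple} if it has exactly two closed subsets.

\begin{lemma}\label{closed}
The closed sets are precisely the sets of all irreducible representations of the finite quotients of $G$. A closed set has the same order as the corresponding quotient, and it is simple if and only if this quotient is simple.
\end{lemma}

\begin{proof}
Let $S$ be closed. The matrix coefficients of its members span a finite dimensional space of functions on $G$, which is closed under multiplication. Each function in this space satisfies a polynomial equation, so it takes finitely many values. Hence the image $G_S$ of $G$ in $\GL(\bigoplus_{V\in S}V)$ is finite. By Burnside's theorem every irreducible representation of $G_S$ occurs in a positive tensor power of $\bigoplus_{V\in S} V$, so it belongs to $S$. The converse is clear. The order of $G_S$ is the sum of the squares of the ranks, and closed subsets of $S$ correspond to quotients of $G_S$.
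\end{proof}

\subsection{The groups $\SL(2,\FF_Q)$}

By Dickson's theorem (see \cite[II.8]{Hu}) a maximal subgroup of $\PSL(2,\FF_Q)$ is one of the following:
\begin{enumerate}
\item a Borel subgroup,
\item a dihedral group of order at most $2(Q+1)$,
\item $A_4$, $S_4$ or $A_5$,
\item $\PSL(2,\FF_{Q_0})$ or $\PGL(2,\FF_{Q_0})$ for a proper subfield $\FF_{Q_0}\subset \FF_Q$.
\end{enumerate}
These subgroups fall into $O(\log Q)$ conjugacy classes.

\begin{lemma}\label{no-p-index}
For $Q\ge 13$ the group $\PSL(2,\FF_Q)$ has no proper subgroup whose index is a power of $p$.
\end{lemma}

\begin{proof}
The prime-to-$p$ part of its order is at least $(Q^2-1)/2$. For a subgroup from the above list the prime-to-$p$ part of the order is at most $\max(60,2(Q+1))$, which is smaller.
\end{proof}

The next lemma is an easy instance of the counting results of Liebeck and Shalev \cite{LiS}. We give the argument in the form that we need.

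\begin{lemma}\label{count-0}
If $g\ge 2$ then the surjections $\Gamma\to \SL(2,\FF_Q)$ give at least $(1-o(1))Q^{6g-6}$ isomorphism classes of absolutely irreducible representations.
\end{lemma}

\begin{proof}
For a finite group $G$ the formula of Frobenius says that
$$|\Hom(\Gamma,G)|=|G|^{2g-1}\sum_{\chi}\chi(1)^{2-2g},$$
where $\chi$ runs over the irreducible characters. So for $G=\SL(2,\FF_Q)$ there are at least $|G|^{2g-1}\sim Q^{6g-3}$ homomorphisms.

For large $Q$ the maximal subgroups of $G$ are the preimages of those of $\PSL(2,\FF_Q)$. There are $Q+1$ Borel subgroups. Each has order $Q(Q-1)$ and at most $Q+3$ irreducible characters, so together they receive $O(Q^{4g})$ homomorphisms. Any other maximal subgroup $P$ has order $O(Q^{3/2})$, and its conjugates receive at most $|G|\cdot |P|^{2g-1}$ homomorphisms. These subgroups therefore contribute $O(Q^{3g+3/2}\log Q)$. Both contributions are $o(Q^{6g-3})$ since $g\ge 2$.

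Thus there are at least $(1-o(1))Q^{6g-3}$ surjections. They are absolutely irreducible, and two of them are isomorphic only if they are conjugate under $\PGL(2,\FF_Q)$, a group of order $Q^3-Q$.
\end{proof}

We also use one consequence of the classification of finite simple groups.

\begin{theorem}\emph{(see \cite{KLST})}\label{order}
Two non-isomorphic finite simple groups of the same order are either $\PSL(3,\FF_4)$ and $\PSL(4,\FF_2)$, or the groups of types $B_n$ and $C_n$, $n\ge 3$, over the same field of odd order. In particular, for $Q\ge 4$ the group $\PSL(2,\FF_Q)$ is the only simple group of its order.
\end{theorem}

\subsection{Moduli of rank $2$ bundles and the Frobenius pull-back}\label{moduli}

Let $C$ be a smooth connected projective curve of genus $g\ge 2$ over an algebraically closed field $k$ of characteristic $p$. Let $\cB$ be the stack of rank $2$ vector bundles on $C$ with trivialized determinant and let $\cE$ be the universal bundle. The semistable locus $\cB^{ss}$ has a moduli space $M$, which is an integral projective variety of dimension $d=3g-3$. Non-isomorphic stable bundles give distinct points of $M$.

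Put $\cL=\det R\Gamma(C,\cE)^{-1}$. For any vector bundle $W$ on $C$ we have
\begin{equation}\label{det}
\det R\Gamma(C,\cE\otimes W)^{-1}\simeq \cL^{\rk W}.
\end{equation}
Indeed, in $K_0(C)$ the class of $W$ differs from $\rk W\cdot[\cO_C]$ by a combination of classes of points, and these contribute trivially because $\det \cE$ is trivial.

If $\chi(W)=0$ then the line bundle (\ref{det}) has a canonical section $\theta_W$, which vanishes at $E$ if and only if $H^0(C,E\otimes W)\ne 0$. By the Riemann--Roch theorem $\theta_W$ vanishes at every bundle that is not semistable. The following facts hold in all characteristics (see \cite{Fa} and \cite{Ses}). For sufficiently divisible $r$ the restriction of $\cL^r$ to $\cB^{ss}$ descends to an ample line bundle $L$ on $M$, sections of its powers descend to $M$, and $L$ is generated by the sections $\theta_W$ with $\rk W=r$.

Pulling back a family of bundles on $C\times S$ by the absolute Frobenius morphism of $C\times S$ is functorial in the $k$-scheme $S$. So it defines a morphism of $k$-stacks $f:\cB\to \cB$. On $k$-points it is given by $E\mapsto F_C^*E$.

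\begin{lemma}\label{scaling}
We have $f^*\cL\simeq \cL^{p^2}$. Moreover, for $Q=p^j$ the iterate $f^j$ factors through the relative Frobenius morphism $\cB\to \cB^{(Q)}$.
\end{lemma}

\begin{proof}
The absolute Frobenius morphism of $C\times S$ is the composition
$$C\times S\xrightarrow{\ F_{C/k}\times 1\ } C^{(p)}\times S\longrightarrow C\times S ,$$
in which the second map is the base change of $F_S$. Pulling back by the second map is the relative Frobenius morphism $\cB\to\cB^{(p)}$, where $\cB^{(p)}$ is the analogous stack for $C^{(p)}$. It takes the line bundle $\cL'$ on $\cB^{(p)}$ corresponding to $\cL$ to $\cL^p$. Pulling back by the first map is a morphism $\cB^{(p)}\to \cB$. By the projection formula and (\ref{det}) for the rank $p$ bundle $(F_{C/k})_*\cO_C$, it takes $\cL$ to $(\cL')^p$. This proves the first assertion. The same factorization for the $j$-th power of Frobenius proves the second.
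\end{proof}

\begin{theorem}\emph{(Lange--Pauly, see \cite{LP})}\label{base-point}
There exists a stable rank $2$ vector bundle $E$ on $C$ with trivial determinant such that $F_C^*E$ is not semistable.
\end{theorem}

\subsection{Linear systems with base points}

\begin{lemma}\label{Bezout}
Let $M$ be an integral projective variety of dimension $d\ge 1$ over an algebraically closed field, let $\pi:M\to \PP^d$ be a finite morphism of degree $D$ and put $L=\pi^*\cO(1)$. Let $t_0,\dots,t_d$ be sections of $L^a$, $a\ge 1$, not all zero. Let $U$ be the complement of their common zeros and let $t:U\to \PP^d$ be the morphism they define.
\begin{enumerate}
\item If $U\ne M$ then $\deg t<a^dD$.
\item The set $\{x\in U: t(x)=\pi(x)\}$ has at most $\deg t+dDa^{d-1}$ isolated points.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde M\subset M\times \PP^d$ be the closure of the graph of $t$. It is the blow-up of the base ideal. On $\tilde M$ put $A=aL$ and let $B$ be the pull-back of the hyperplane class from the second factor. Then $A$ and $B$ are nef, $A+B$ is ample and $B^d=\deg t$. The class $A-B$ is represented by an effective Cartier divisor $E$, which is non-zero if $U\ne M$. For $1\le i\le d$ we have
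$$A^d-A^{d-i}B^i=\sum_{h=0}^{i-1}E\cdot A^{d-1-h}B^h\ge 0 .$$
If $E\ne 0$ then $E\cdot (A+B)^{d-1}>0$, so for $i=d$ at least one term of this sum is positive. This proves 1.

To prove 2, pull back the diagonal by $(\pi,t):\tilde M\to \PP^d\times \PP^d$. The normal bundle of the diagonal is globally generated. So each distinguished variety of this intersection contributes a cycle of non-negative degree, and each isolated point contributes at least $1$ (see \cite[Section 6.1, Proposition 7.1 and Theorem 12.1]{Fu}). The total degree is $\sum_{i=0}^dL^{d-i}B^i$. The last term equals $\deg t$, and by the above inequality $L^{d-i}B^i\le a^iD$ for $i<d$.
\end{proof}

\section{Local systems with finite monodromy}

In the first two subsections $C$ is as in Subsection \ref{moduli}.

\subsection{Counting representations in characteristic $p$}

\begin{proof}[Proof of Theorem \ref{main2}]
We keep the notation of Subsection \ref{moduli}. Choose linear combinations $u_0,\dots,u_d\in H^0(\cB,\cL^r)$ of the sections $\theta_W$ that have no common zero on $M$. Their common zeros on $\cB$ are exactly the bundles that are not semistable. They define a finite morphism $\pi:M\to \PP^d$ with $\pi^*\cO(1)=L$. Let $D$ be its degree.

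Let $Q=p^j$. By Lemma \ref{scaling} the pull-backs of the $u_i$ by $f^j$ give sections of $L^{Q^2}$ on $M$. The complement $U_j$ of their common zeros consists of the bundles whose $j$-th Frobenius pull-back is semistable. It contains the trivial bundle. The morphism $f^j$ descends to a morphism $U_j\to M$, denoted by the same symbol, and our sections define $\pi\circ f^j$. A bundle with semistable Frobenius pull-back is semistable, so $f^j:U_j\to M$ is the $j$-th iterate of the rational map $f:U_1\to M$. Its degree is therefore $\delta^j$, where $\delta=\deg f$.

By Theorem \ref{base-point} we have $U_1\ne M$. So Lemma \ref{Bezout} gives $D\delta<p^{2d}D$, that is,
\begin{equation}\label{drop}
\delta<p^{2d}.
\end{equation}

We claim that for $Q>D$ the closed subset $T_j=\{x\in U_j: \pi(f^j(x))=\pi(x)\}$ of $U_j$ is finite. Suppose that it contains an integral curve $Z$. By Lemma \ref{scaling} the morphism $f^j$ factors through the relative Frobenius morphism $U_j\to U_j^{(Q)}$. Hence the function field of $\pi(Z)$ is contained in $k(Z)^Q$. An element $z\in k(Z)$ that is not a $p$-th power then has degree at least $Q$ over this function field. On the other hand, let $R$ be the local ring of $\PP^d$ at the generic point of $\pi(Z)$ and lift $z$ to the stalk of $\pi_*\cO_M$ at this point. Since $R$ is normal, the lift satisfies a monic equation of degree at most $D$ over $R$. So $Q\le D$, which proves the claim.

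Now Lemma \ref{Bezout} with $a=Q^2$ shows that for $Q>D$
$$|T_j|\le D\delta^j+dDQ^{2d-2}.$$
By (\ref{drop}) this is $O(Q^{2d-\varepsilon})$ for some $\varepsilon>0$.

It remains to embed the set of our representations into $T_j$. Let $\rho:\pi_1(C)\to \SL(2,\FF_Q)$ be absolutely irreducible and let $E_\rho$ be the vector bundle obtained by tensoring the associated $\FF_Q$-local system with $\cO_C$ (cf.\ \cite{LS}). It has trivial determinant and \'etale locally its transition matrices have entries in $\FF_Q$, so $(F_C^j)^*E_\rho\simeq E_\rho$.

The bundle $E_\rho$ becomes trivial on a connected Galois \'etale covering $C'\to C$. A line subbundle of non-negative degree would pull back to a constant line in $\cO_{C'}^{\oplus 2}$, invariant under $\rho$. So $E_\rho$ is stable and it defines a point of $U_j$ fixed by $f^j$. Passing to a covering that trivializes two such bundles, we see that $\Hom(E_\rho,E_{\rho'})=\Hom_{\pi_1(C)}(\rho,\rho')\otimes_{\FF_Q} k$. Hence non-isomorphic representations give distinct points of $T_j$.
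\end{proof}

\begin{corollary}\label{lost}
For all large $Q$ some surjection $\hG\to \PSL(2,\FF_Q)$ does not factor through $\spe$.
\end{corollary}

\begin{proof}
By Theorem \ref{main2} and Lemma \ref{count-0}, for large $Q$ there is a surjection $\rho:\hG\to \SL(2,\FF_Q)$ that does not factor through $\spe$. If $p=2$ there is nothing more to prove.

Let $p$ be odd and suppose that the kernel $K$ of the projectivization of $\rho$ contains $\ker(\spe)$. Then $K\subset \hG$ and $\spe(K)\subset \pi_1(C)$ have the same index. So they correspond to coverings of $\Sigma$ and of $C$ of the same genus $g'$, and each of them has exactly $2^{2g'}$ homomorphisms to $\{\pm 1\}$. It follows that $\rho|_K:K\to\{\pm 1\}$ factors through $\spe(K)$. But then $\rho$ is trivial on $\ker(\spe)$, a contradiction.
\end{proof}

\subsection{Retracts of profinite surface groups}

\begin{proposition}\label{retract}
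Let $e$ be an idempotent endomorphism of $\hG$. Assume that for every prime $r\ne p$ all homomorphisms $\hG\to \FF_r$ are trivial on $\ker e$. Then for $Q\ge 13$ every surjection $\hG\to \PSL(2,\FF_Q)$ is trivial on $\ker e$.
\end{proposition}

\begin{proof}
We first show that every open subgroup $K\supset e(\hG)$ has $p$-power index. Suppose that a prime $r\ne p$ divides the index. Choose $a,b\in H^1(\hG,\FF_r)=H^1(\Sigma,\FF_r)$ whose cup product is non-zero on $\Sigma$. By assumption $e^*a=a$ and $e^*b=b$, so
$$e^*(a\cup b)=a\cup b\ne 0$$
in $H^2(\hG,\FF_r)$. The subgroup $K\cap \Gamma$ corresponds to a covering of $\Sigma$ of degree divisible by $r$, so $a\cup b$ vanishes in $H^2(K\cap \Gamma,\FF_r)$. Since $K$ is the profinite completion of $K\cap\Gamma$, the map $H^2(K,\FF_r)\to H^2(K\cap \Gamma,\FF_r)$ is injective (see \cite[I.2.6, Exercises]{Se}). Thus $a\cup b$ vanishes on $K$. As $e$ factors through $K$, we get $e^*(a\cup b)=0$, a contradiction.

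Now put $G=\PSL(2,\FF_Q)$ and let $N_1,\dots,N_t$ be all the open normal subgroups of $\hG$ with quotient isomorphic to $G$. Since $G$ is simple and non-abelian, $\hG$ surjects onto $P=\prod_i\hG/N_i\simeq G^t$. By the first part of the proof the image $B$ of $e(\hG)$ in $P$ has $p$-power index. For each factor $G_i$ of $P$ the index $[G_i:G_i\cap B]=[BG_i:B]$ divides $[P:B]$. So $G_i\subset B$ by Lemma \ref{no-p-index}, and therefore $B=P$.

It follows that $e^{-1}(N_1),\dots,e^{-1}(N_t)$ are $t$ distinct open normal subgroups with quotient $G$. So they are the subgroups $N_1,\dots,N_t$ in some order, and all of them contain $\ker e$.
\end{proof}

\begin{corollary}\label{no-section}
The specialization map $\spe:\hG\to \pi_1(C)$ has no continuous group-theoretic section.
\end{corollary}

\begin{proof}
If $\sigma$ is a section then $e=\sigma\circ \spe$ is idempotent and $\ker e=\ker(\spe)$. For $r\ne p$ the space $H^1(C,\FF_r)$ has dimension $2g$, so Proposition \ref{retract} applies to $e$. Its conclusion contradicts Corollary \ref{lost}.
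\end{proof}

\subsection{Comparison of periodic local systems}

From now on $C$ is again the base change of a curve $C_0$ over $\FF_q$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $e$ be the idempotent attached to $\Phi$ by Lemma \ref{idempotent} and put $H=\hG/\ker e$. We claim that
\begin{equation}\label{differ}
s_m(H)\ne s_m(\pi_1(C))
\end{equation}
for some $m$. If this happens for a prime $m\ne p$ then we are done. Otherwise for all primes $r\ne p$ we have
$$s_r(H)=s_r(\pi_1(C))=\frac{r^{2g}-1}{r-1}=s_r(\hG).$$
So every homomorphism $\hG\to \FF_r$ factors through $H$. Take $Q$ large and let $m$ be the order of $\PSL(2,\FF_Q)$. By Theorem \ref{order} the number $s_m$ counts the quotients isomorphic to this group. Proposition \ref{retract} gives $s_m(H)=s_m(\hG)$, whereas Corollary \ref{lost} gives $s_m(\pi_1(C))<s_m(\hG)$. This proves the claim.

Fix $m$ satisfying (\ref{differ}). The groups $H$ and $\pi_1(C)$ have finitely many quotients of order $m$. The irreducible representations of these quotients are periodic. For $H$ this is Lemma \ref{idempotent}, and for $\pi_1(C)$ it holds because $\Fr$ permutes this finite set of representations. Let $n$ be a common multiple of their periods.

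Every member of $\Irr(\Sigma)^{\Phi^n}$ with finite monodromy factors through $H$. So by Lemma \ref{closed} the set $\Irr(\Sigma)^{\Phi^n}$ contains exactly $s_m(H)$ simple closed subsets of order $m$. In the same way $\Irr(C)^{\Fr^n}$ contains exactly $s_m(\pi_1(C))$ of them. Closedness, order and simplicity are defined in terms of ranks and multiplicities, so a bijection as in the theorem would contradict (\ref{differ}).
\end{proof}

\begin{remark}
The classification of finite simple groups enters only through Theorem \ref{order}. It is not needed if one assumes that the identification in Conjecture \ref{conj} preserves finite monodromy groups, for example if it comes from an equivalence of tensor categories.
\end{remark}

\section{Regular endomorphisms}

In this section $g\ge 2$. Let $B_N=\Hom(\Gamma,\GL(N))/\!\!/\GL(N)$ be the moduli space of local systems of rank $N$ on $\Sigma$. It is a normal irreducible affine variety (see \cite[Theorem 11.1]{Si}). The irreducible local systems form a smooth open subset $B_N^s$, whose complement has codimension at least $2$. The tangent space to $B_N^s$ at $V$ is $\Ext^1(V,V)$.

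\begin{definition}\label{regular}
An endomorphism $\Phi$ of $\Loc(\Sigma)$ is \emph{regular in rank $N$} if there is a morphism $\varphi_N:B_N^s\to B_N^s$, defined over $\RR$, such that for every irreducible $V$ of rank $N$ we have $\varphi_N(V)=\Phi(V)$, and the differential of $\varphi_N$ at $V$ is the map $\Ext^1(V,V)\to \Ext^1(\Phi (V),\Phi (V))$ induced by $\Phi$.
\end{definition}

The condition on differentials says that $\varphi_N$ describes $\Phi$ also on the points of the moduli stack with values in the dual numbers.

\subsection{Scaling of the symplectic form}

We compute Yoneda extensions in $\Loc(\Sigma)$. This is a Serre subcategory of the category of all $\CC[\Gamma]$-modules, so the natural map $\Ext^2(\one,\one)\to H^2(\Gamma,\CC)=\CC$ is injective. It is also surjective, because its image contains the cup products of classes of degree one. Hence an endomorphism $\Phi$ acts on $\Ext^2(\one,\one)$ by a scalar $c(\Phi)$.

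Goldman's symplectic form $\omega$ on $B_N^s$ (see \cite{Go}) is given at $V$ by the cup product followed by the trace:
$$\Ext^1(\one,V^{\vee}\otimes V)\otimes \Ext^1(\one,V^{\vee}\otimes V)\longrightarrow \Ext^2(\one,\one).$$
Exact tensor functors respect this pairing. So if $\Phi$ is regular in rank $N$ then
\begin{equation}\label{omega}
\varphi_N^*\omega=c(\Phi)\,\omega .
\end{equation}

\begin{proposition}\label{bounded}
Let $N\ge 2$ and $(g,N)\ne (2,2)$. If $\Phi$ is regular in rank $N$ then $c(\Phi)=0$ or $|c(\Phi)|=1$.
\end{proposition}

\begin{proof}
Write $\varphi=\varphi_N$ and assume that $c=c(\Phi)\ne 0$. Since $B_N$ is normal and affine, $\varphi$ extends to a morphism $B_N\to B_N$.

Let $X\subset B_N^s$ be the locus of local systems with trivial determinant. It is a symplectic submanifold of complex dimension $2b$, where $b=(N^2-1)(g-1)$. As $\Phi$ commutes with determinants, $\varphi$ maps $X$ to itself, and by (\ref{omega}) it is a local isomorphism there. Moreover, $\varphi$ commutes with duality and with complex conjugation. So it preserves the fixed locus $Y\subset X$ of the antiholomorphic involution $V\mapsto \bar V^{\vee}$. This locus is a semialgebraic manifold of real dimension $2b$, so it has finitely many connected components. Its tangent spaces are real forms of those of $X$, so $|\omega^b|$ is a positive density on $Y$. We write $\vol$ for the associated measure.

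Let $\cU\subset B_N$ be the compact semialgebraic set of representations with values in $\SU(N)$ and put $\cU^s=\cU\cap X$. This is an open subset of $Y$. By the Narasimhan--Seshadri theorem $\cU^s$ is diffeomorphic to the moduli space of stable bundles of rank $N$ with trivial determinant on a complex curve of genus $g$. For $(g,N)\ne (2,2)$ it is connected and simply connected (see \cite{DU}), and it has finite volume (see \cite{Wi} and \cite{Sen}). Counting parameters of direct sums, we find
$$2b-\dim_{\RR}(\cU\setminus \cU^s)=4(N-1)(g-1)-2\ge 6 .$$

For $n\ge 1$ let $Y_n$ be the component of $Y$ containing $\varphi^n(\cU^s)$ and put $Z_n=\varphi^n(\cU\setminus \cU^s)$. The set $Z_n$ is compact and semialgebraic, of dimension at most $2b-6$. By compactness of $\cU$ the local diffeomorphism
$$\varphi^n:\ \cU^s\setminus \varphi^{-n}(Z_n)\longrightarrow Y_n\setminus Z_n$$
is proper. On both sides we have removed closed semialgebraic subsets of codimension at least $6$, which affects neither connectedness nor fundamental groups. So this map is a finite covering with a connected and simply connected total space, and its degree is $|\pi_1(Y_n)|$. Using (\ref{omega}) we obtain
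$$|c|^{nb}\vol(\cU^s)=|\pi_1(Y_n)|\cdot \vol(Y_n).$$
The right hand side takes only finitely many values as $n$ varies. Hence $|c|=1$.
\end{proof}

\subsection{Fixed points in rank one}

\begin{proof}[Proof of Theorem \ref{main3}]
The morphism $\varphi_1$ is a group endomorphism of the torus $B_1=H^1(\Sigma,\ZZ)\otimes\CC^*$. So it is given by an endomorphism $A$ of $H^1(\Sigma,\ZZ)$. By (\ref{omega}) $A$ multiplies the intersection form by $c(\Phi)$, and hence $\det A=c(\Phi)^g$. By Proposition \ref{bounded} we have $\det A\in\{0,1,-1\}$.

Let $\alpha_1,\dots,\alpha_{2g}$ be the Frobenius eigenvalues of $C_0$. They have absolute value $\sqrt q$ and their product is $q^g$. By class field theory $\Fr^n$ fixes exactly $\prod_i(1-\alpha_i^n)$ local systems of rank one. The number of fixed points of $\varphi_1^n$ is $|\det(1-A^n)|$ if this determinant is non-zero, and it is infinite otherwise.

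Suppose that the two numbers agree for all $n$. Let $\lambda_1,\dots,\lambda_r$ be the non-zero eigenvalues of $A$, listed with multiplicities. None of them is a root of unity. The sequences $(z^n)_{n\ge 1}$, $z\in \CC^*$, are linearly independent, so in the group ring $\ZZ[\CC^*]$ we have
\begin{equation}\label{group-ring}
\prod_{i=1}^r(1-[\lambda_i])^2=\prod_{i=1}^{2g}(1-[\alpha_i])^2 .
\end{equation}
Choose a homomorphism of abstract groups $h:\CC^*\to \RR$ that does not vanish at any $\lambda_i$ or $\alpha_i$, and substitute $\exp(h(z)x)$ for $[z]$. Comparing the orders of vanishing at $x=0$ we get $r=2g$. So $\det A=\pm 1$ and all the $\lambda_i$ are algebraic units. Then only units occur on the left hand side of (\ref{group-ring}). But $[q^{2g}]$ occurs on the right hand side with coefficient $1$, being the only term of the largest absolute value. This is a contradiction.
\end{proof}

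\subsection{What remains of the conjecture?}

The obstruction in Theorem \ref{main} involves tensor products of local systems of large rank, and the one in Theorem \ref{main3} needs a morphism. So our results do not exclude a rational dynamical system in one fixed rank, unrelated to the other ranks. The first of the following questions is what is left of Kontsevich's proposal in this setting.

\begin{question}
Let $C_0$ be a curve of genus $g\ge 2$ over $\FF_q$.
\begin{enumerate}
\item Fix $N\ge 2$. Is there a rational self-map of a variety over $\QQ$ such that for every $n$ the fixed points of its $n$-th iterate are in Galois equivariant bijection with the rank $N$ members of $\Irr(C)^{\Fr^n}$?
\item What is the optimal exponent in Theorem \ref{main2}, and does it depend on the curve or only on $g$ and $p$?
\end{enumerate}
\end{question}

For the second question the proof gives the upper bound $\max(\log_p\delta,\,6g-8)$, where $\delta$ is the degree of the rational map $E\mapsto F_C^*E$ on $M$.

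\end{document}
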